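\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\renewcommand*{\thesubsection}{\alph{subsection}.}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem*{conj}{Palis' conjecture}
\newcommand{\eps}{\varepsilon}

\title{Almost every Lorenz map is regular or stochastic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textsc{Abstract:}
A contracting Lorenz map of the interval or the circle is increasing on both sides of one point, where it may jump and where its derivative vanishes like a power. We assume a negative Schwarzian derivative and allow any two real critical orders larger than $1$. We prove that in every monotone family of such maps, Lebesgue-almost every parameter is of one of two types. Either almost every orbit converges to one of at most two attracting cycles, or almost every orbit lies in the basin of a single hyperbolic absolutely continuous invariant measure. Nothing is assumed about Lyapunov exponents or critical orbits. This proves Palis' conjecture on physical measures for these families. The proof uses neither complex analysis nor renormalization theory.

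\tableofcontents

\section{Introduction}

Given a map $f$ of an interval or of the circle, one would like to know how a typical orbit is distributed. The \emph{basin} of an invariant probability $\mu$ consists of the points $x$ for which $\frac1n\sum_{k<n}\delta_{f^kx}$ converges weakly to $\mu$. The measure is \emph{physical} if its basin has positive Lebesgue measure. The two basic examples are attracting cycles and ergodic absolutely continuous invariant probabilities. We call a measure of the second kind \emph{hyperbolic} if the Lyapunov exponent
$$\chi(x)=\limsup_{n\to\infty}\frac1n\log|(f^n)'(x)|$$
is positive at $\mu$-almost every point.

One line of work, summarized by Viana's conjecture \cite{Vi}, derives physical measures from non-zero exponents. Keller \cite{Ke} did so for interval maps with negative Schwarzian derivative. Delplanque \cite{De} proved that for any $\mathcal C^r$ map of the interval or the circle, almost every point whose exponent exceeds $\frac1r\log^+\|f'\|_\infty$ lies in the basin of a hyperbolic absolutely continuous measure. For diffeomorphisms, see \cite{Bu,BOB}. These theorems do not tell us when the exponent is non-zero. That can fail for individual maps, but it is expected to be typical \cite{Pa}:

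\begin{conj}
For Lebesgue-almost every parameter in a typical family, there are finitely many physical measures and their basins cover almost every point. In dimension one, each of them is an attracting cycle or is absolutely continuous.
\end{conj}

Lyubich \cite{Ly} proved this for the quadratic family. His theorem was extended to other unimodal families in \cite{ALM,AM,ALS,Cl}. All these proofs go through holomorphic dynamics and renormalization, and they concern one critical point of even integer order. For several critical points, Smania \cite{Sm} showed that solenoidal attractors of bounded type are negligible. For critical homeomorphisms of the circle, \'Swi\k{a}tek \cite{Sw} showed that irrational rotation numbers are negligible.

Contracting Lorenz maps are the other classical family of one-dimensional maps. They describe geometric Lorenz flows whose singularity is dissipative. They have two independent critical orbits, and their critical order is a ratio of eigenvalues, so it is usually not an integer. Rovella \cite{Ro} and Metzger \cite{Me} found sets of parameters of positive measure with an absolutely continuous invariant measure, by perturbing special maps. The possible attractors are described in \cite{KS,BPP}. Renormalization behaves much worse than for unimodal maps: its geometry can degenerate, and there are infinitely renormalizable Lorenz maps with no physical measure \cite{MW}. To our knowledge, the behavior of almost every parameter was unknown even in the standard family of Corollary \ref{cor:main} below. We determine it here.\\

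Let $I$ be the circle $\mathbb R/\mathbb Z$ or a compact interval with $0$ in its interior. We write $A\asymp B$ when $A/B$ lies between two positive constants. A \emph{Lorenz map} is a $\mathcal C^3$ map $f:I\setminus\{0\}\to I$ such that:
\begin{itemize}
\item[i)] $f'>0$, and the Schwarzian derivative $f'''/f'-\frac32(f''/f')^2$ is negative;
\item[ii)] for some real numbers $\ell_-,\ell_+>1$, we have $f'(x)\asymp|x|^{\ell_\pm-1}$ as $x\to0^\pm$;
\item[iii)] if $I$ is an interval, its endpoints are fixed, with multipliers larger than $1$.
\end{itemize}
The \emph{critical values} are $v^\pm=f(0^\pm)$. They may be equal.

Let $w(x)=\operatorname{dist}(x,\partial I)$ on the interval, and $w=1$ on the circle. A family of Lorenz maps $(f_t)$, indexed by an open interval, is \emph{monotone} if $(t,x)\mapsto f_t(x)$ is $\mathcal C^1$ and
\begin{equation}\label{eq:mono}
\partial_tf_t(x)\asymp w(x),\qquad |\log f_t'(x)-\log f_s'(x)|\le C|t-s|,
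\end{equation}
with constants that are uniform in $x$ and locally uniform in the parameters. Families that raise the whole graph in this way go back to \cite{Sw,MM}.

A cycle is \emph{attracting} if its multiplier is less than $1$. We call a Lorenz map
\begin{itemize}
\item \emph{regular} if it has one or two attracting cycles, whose basins together contain both critical values and Lebesgue-almost every point;
\item \emph{stochastic} if it has a hyperbolic ergodic absolutely continuous invariant probability whose basin has full Lebesgue measure.
\end{itemize}

\begin{thm}\label{thm:main}
In every monotone family of Lorenz maps, $f_t$ is regular or stochastic for Lebesgue-almost every $t$. For these parameters, the Lyapunov exponent is a limit and is non-zero at Lebesgue-almost every point.
\end{thm}

Every Lorenz map belongs to a monotone family. On the circle one takes $f+t$. On the interval one composes each branch with the affine map that fixes the endpoint of $I$ on that branch and raises the critical value by $t$. The theorem applies in particular to the following families.

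\begin{cor}\label{cor:main}
\begin{itemize}
\item[i)] Let $\ell_-,\ell_+>1$. For almost every $(v^-,v^+)\in(0,1)\times(-1,0)$, the map of $[-1,1]$ given by
$$x\mapsto\begin{cases}v^--(1+v^-)|x|^{\ell_-}&\text{if }x<0,\\ v^++(1-v^+)\,x^{\ell_+}&\text{if }x>0\end{cases}$$
is regular or stochastic.
\item[ii)] Let $d\ge1$ be an integer. For almost every $t$, the analytic circle map $x\mapsto t+dx-\frac d{2\pi}\sin2\pi x$ is regular or stochastic.
\end{itemize}
\end{cor}

For $d=1$, item ii) is contained in \cite{Sw}. For $d=2$ it concerns the critical double standard family, in which a set of stochastic parameters of positive measure was found in \cite{BMR}.

The main step is the following statement. Let $U(\rho)=(-\rho,\rho)$. A \emph{side} is an interval $(0,y)$ or $(-y,0)$ contained in $I\setminus\{0\}$. We say that $f^n$ is \emph{smooth} on an interval $T$ if $0\notin f^i(T)$ for $0\le i<n$. We say that $f$ is \emph{backward contracting} if, for every $\eps>0$ and all small enough $\rho$, every side $P$ and every $n\geq1$ satisfy
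\begin{equation}\label{eq:BC}
f^n\text{ is smooth on }P\ \text{ and }\ f^n(P)\subset U(\rho)\quad\Longrightarrow\quad|P|<\eps\rho.
\end{equation}
This is a variant of a notion due to Rivera-Letelier \cite{RL}.

\begin{prop}\label{prop:main}
In every monotone family of Lorenz maps, almost every map is backward contracting.
\end{prop}

We do not prove the Collet--Eckmann condition, nor stochastic stability, which is a further part of Palis' program. The proof needs the negative Schwarzian derivative. It also needs $f'>0$, so it says nothing about maps with turning points.\\

The proof does not select parameters inductively. It applies the Lebesgue density theorem to the complement of the periodic windows, an idea that is also present in \cite{Sw,Ly}. Section \ref{sec:prelim} collects standard tools. In Section \ref{sec:param} we use monotonicity to show that Koebe space at a single parameter controls the distortion of a critical orbit as a function of the parameter. Consequently, a side that returns near $0$ with bounded expansion and with Koebe space produces a periodic window whose length is at least a fixed fraction of its distance to that parameter. For almost every parameter this cannot happen at small scales.

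The difficulty is that Koebe space is not available a priori. Section \ref{sec:BC} shows that a lack of space forces an earlier return of a much longer side, and that this cannot be repeated indefinitely. This proves Proposition \ref{prop:main}. Section \ref{sec:meas} estimates the measure of preimages of small sets, by adapting the method of Bruin, Rivera-Letelier, Shen and van Strien \cite{BRSS}; see also \cite{CD} for discontinuous maps. Section \ref{sec:proof} concludes.

\section{Pullbacks and distortion}\label{sec:prelim}

We write $|A|$ for the Lebesgue measure of $A$. On the circle, intervals and iterates are lifted to $\mathbb R$ and lengths are measured there. An image that comes close to $0$ is always lifted close to $0$. Our assumptions are invariant under $(t,x)\mapsto(-t,-x)$, so we often treat only sides of the form $(0,y)$.

Let $\xi_n^\pm=f^{n-1}(v^\pm)$. Let $u^\pm(y)$ be the length of the image by $f$ of the side of sign $\pm$ and length $y$. Then
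\begin{equation}\label{eq:power}
u^\pm(y)\asymp y^{\ell_\pm},\qquad |f(B)|\ge c|B|^{\ell_\pm}
\end{equation}
for every Borel subset $B$ of a short side. We omit the sign when it is clear.

\subsection{The Koebe principle}

An interval $T$ is \emph{$\tau$-inside} an interval $T'\supset T$ if both components of $T'\setminus T$ have length at least $\tau|T|$.

\begin{lem}\label{lem:koebe}
Let $h=f^n$ be smooth on an open interval $W'$, let $T'=(\alpha,\beta)$ be its image, and let $g=h^{-1}$. Then $(h')^{-1/2}$ is convex and $(g')^{-1/2}$ is concave. Moreover:
\begin{itemize}
\item[i)] If $\alpha<z_0<z_1<z_2\le\beta$, then
$$\frac{g(z_2)-g(z_1)}{z_2-z_1}\ge\Big(\frac{z_0-\alpha}{z_2-\alpha}\Big)^2\,\frac{g(z_1)-g(z_0)}{z_1-z_0}.$$
\item[ii)] If $T$ is $\tau$-inside $T'$, then $g(T)$ is $\frac{\tau^2}{1+2\tau}$-inside $W'$, and for $z,z'\in T$,
$$\frac{g'(z)}{g'(z')}\le\Big(1+\frac1\tau\Big)^2,\qquad\Big|\log\frac{g'(z)}{g'(z')}\Big|\le\frac{2|z-z'|}{\tau|T|}.$$
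\end{itemize}
\end{lem}

\begin{proof}
The convexity and the concavity express the sign of the Schwarzian derivative. Since $(g')^{-1/2}$ is concave and positive, $(z-\alpha)^2g'(z)$ is non-decreasing and $(\beta-z)^2g'(z)$ is non-increasing. This gives all the displayed inequalities. The first claim of ii) is the expansion of cross-ratios, see \cite[Section IV.1]{MS}.
\end{proof}

\subsection{Pullbacks}

Let $V$ be an open interval in the interior of $I$, containing $f^nx$. We say that $V$ \emph{pulls back along $(x,n)$} if there is an interval $W\ni x$ on which $f^n$ is smooth and such that $f^n(W)=V$.

\begin{lem}\label{lem:obstr}
Suppose that $V$ does not pull back along $(x,n)$. Then there are $0\le k<n$ and a side $P\ni f^kx$, with critical value $v$, such that $V$ pulls back along $(v,n-k-1)$ to an interval that contains $f(P)$. In particular $f^{n-k}$ is smooth on $P$ and maps it into $V$.
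\end{lem}

\begin{proof}
Take the largest $k$ such that $V$ does not pull back along $(f^kx,n-k)$. Let $W$ be the pullback at $f^{k+1}x$, and let $B$ be the component of $I\setminus\{0\}$ containing $f^kx$. Then $W\not\subset f(B)$, so $W$ contains an endpoint of $f(B)$. This endpoint is not in $\partial I$, so it is a critical value.
\end{proof}

\subsection{Cycles and expanding sets}

We call $f$ \emph{non-degenerate} if the orbits of $v^\pm$ avoid $\{0\}\cup\partial I$ and no cycle has multiplier $1$.

We use Ma\~n\'e's theorem \cite{Ma} in the following form. Let $X$ be a compact forward invariant set of a $\mathcal C^2$ map of the interval or the circle, different from the whole circle. If $X$ contains no critical point and all its cycles are hyperbolic repelling, then $X$ is \emph{expanding}: some iterate has derivative larger than $2$ in modulus on $X$.

\begin{lem}\label{lem:basic}
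\begin{itemize}
\item[i)] In a monotone family, almost every map is non-degenerate.
\item[ii)] The basin of an attracting cycle contains a side, so there are at most two such cycles. If $f$ is non-degenerate, the basin also contains the critical value of this side.
\item[iii)] Let $f$ be non-degenerate and let $V\ni0$ be an open interval. The set $X_V$ of points that never enter $V$ and are not in the basin of an attracting cycle is compact and expanding. Its $\delta$-neighborhood has measure $O(\delta^\sigma)$ for some $\sigma>0$.
\end{itemize}
\end{lem}

\begin{proof}
i) The functions $v^\pm(t)$ are strictly increasing, so they stay in the interior of $I$, and so do their orbits. Each $\xi_n^\pm(t)$ is strictly increasing on every interval where it is defined, so it has countably many zeros. Since $\partial_tf_t^n>0$ in the interior of $I$, the set $\{f_t^n(x)=x\}$ is locally a $\mathcal C^1$ graph $t=t(x)$. The multiplier is $1$ exactly where $t'(x)=0$, and Sard's theorem concludes.

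ii) This is Singer's argument. Let $x$ be attracting, of period $n$. Let $T\ni x$ be the largest open interval on which $f^n$ is smooth and has no other fixed point. Then $f^n(T)\subset T$ and $T$ lies in the basin. If no $f^i(T)$ were a side, both endpoints of $T$ would be fixed by $f^n$ with multiplier at least $1$. This contradicts the convexity of $((f^n)')^{-1/2}$. So some $f^i(T)$ is a side. If $f$ is non-degenerate, the corresponding point $\xi_n$ lies in it.

iii) Modify $f$ inside $V$ to get a $\mathcal C^2$ map, and apply Ma\~n\'e's theorem. The set $X_V$ contains no interval, since such an interval would grow until it meets $V$. Small intervals centered on $X_V$ are mapped with bounded distortion onto intervals of definite size, which contain gaps of $X_V$ of definite size. Hence $X_V$ is uniformly porous, and this implies the estimate.
\end{proof}

\section{From phase space to parameter space}\label{sec:param}

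Let $(f_t)$ be a monotone family. After restricting the parameter interval, we may assume that all constants are uniform in $t$.

\subsection{A Koebe principle for the parameter}

\begin{lem}\label{lem:param}
Fix $t_0$ and $\tau>0$. There is $C$ such that the following holds for all large $N$. Let $v(t)$ be one of the two critical values, and let $\xi(t)=f_t^N(v(t))$. Suppose that, for $f_{t_0}$, an interval $T'$ pulls back along $(v(t_0),N)$. Let $T$ be a compact interval, $\tau$-inside $T'$, with $\xi(t_0)$ in its interior. Let $W_0$ be the pullback of $T$, and let $D_0=|T|/|W_0|$.
\begin{itemize}
\item[i)] The function $\xi$ maps an interval $\omega\ni t_0$ of length at most $C/N$ homeomorphically onto $\operatorname{int}T$. For every interval $J\subset T$, the proportion of $t\in\omega$ with $\xi(t)\in J$ is at least $|J|/(C|T|)$.
\item[ii)] Let $t\in\omega$, and suppose that $\xi(t_0)$ and $\xi(t)$ are at distance more than $\delta$ from $\partial T$. Then, within distance $\delta/(CD_0)$ of $v(t)$, the map $f_t^N$ is smooth and its derivative is at most $CD_0$.
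\end{itemize}
\end{lem}

\begin{proof}
Write $f=f_{t_0}$. For $0\le k\le N$, let
$$W_k=f^k(W_0),\qquad h_k=f^{N-k}:W_k\to T,\qquad D_k=|T|/|W_k|.$$
By Lemma \ref{lem:koebe}, $h_k'\asymp D_k$, and the distance from $W_k$ to $\partial I$ is at least $c|W_k|$. So for $k<N$ the function $w$ is comparable on $W_k$ to a number $w_k\ge c|W_k|$. Since $f'$ is bounded,
\begin{equation}\label{eq:wD}
w_kD_{k+1}\ge c|T|.
\end{equation}

Call a pair $(t,x)$ \emph{confined} if $x_k=f_t^k(x)$ belongs to $W_k$ for all $0\le k\le N$. This is a closed condition. For such a pair, let $z_k=h_k(x_k)\in T$. Then
$$z_{k+1}-z_k=h_{k+1}(f_tx_k)-h_{k+1}(fx_k).$$
By \eqref{eq:mono}, this number has the sign of $t-t_0$, and its modulus is comparable to $|t-t_0|w_kD_{k+1}$. So the sequence $(z_k)$ is monotone. With \eqref{eq:wD}, we get
\begin{equation}\label{eq:sum}
\sum_{k<N}|z_{k+1}-z_k|\le|T|,\qquad N|t-t_0|\le C.
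\end{equation}
Monotonicity of $(z_k)$ has a second consequence. If $z_0$ and $z_N$ lie in $\operatorname{int}T$, then so do all the $z_k$, and every nearby pair is confined.

Next we estimate derivatives. Fix $i$, and let $d_k=h_k'(x_k)\,(f_t^{k-i})'(x_i)$ for $i\le k\le N$. Then
$$\frac{d_{k+1}}{d_k}=\frac{h_{k+1}'(f_tx_k)}{h_{k+1}'(fx_k)}\cdot\frac{f_t'(x_k)}{f'(x_k)}.$$
By Lemma \ref{lem:koebe} and \eqref{eq:mono}, the logarithm of this ratio has modulus at most $C|z_{k+1}-z_k|/|T|+C|t-t_0|$. By \eqref{eq:sum}, $d_N\asymp d_i$. Thus every confined pair satisfies
\begin{equation}\label{eq:der}
(f_t^{N-i})'(x_i)\asymp D_i\qquad(0\le i\le N).
\end{equation}

For $x=v(t)$, the point $z_0$ lies between $\xi(t_0)$ and $z_N=\xi(t)$. Hence, as $t$ moves away from $t_0$, the pair $(t,v(t))$ stays confined until $\xi(t)$ reaches $\partial T$. By \eqref{eq:sum}, this happens within distance $C/N$ of $t_0$, in both directions. This defines $\omega$. The function $v$ is increasing and bi-Lipschitz, so almost everywhere on $\omega$,
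$$\xi'(t)=v'(t)(f_t^N)'(x_0)+\sum_{k<N}\partial_tf_t(x_k)\,(f_t^{N-k-1})'(x_{k+1})\asymp D_0+\sum_{k<N}w_kD_{k+1}.$$
The right-hand side does not depend on $t$, which proves i).

For ii), keep $t$ fixed and move $x$ away from $v(t)$. The points $z_0$ and $z_N$ start at distance more than $\delta$ from $\partial T$. By \eqref{eq:der}, they move at speed at most $CD_0$ while the pair is confined. So the pair stays confined for $|x-v(t)|\le\delta/(CD_0)$.
\end{proof}

\subsection{Tight returns create windows}

\begin{definition}[Tight return]
Let $0<\eta\le1$. An $\eta$-tight return at scale $\rho$ consists of a side $P$, with critical value $v$, and an integer $n\ge1$, such that:
\begin{itemize}
\item[i)] $|P|\ge\eta\rho$, the map $f^n$ is smooth on $P$, and $f^n(P)\subset U(\rho)$;
\item[ii)] the open $\eta\rho$-neighborhood of the convex hull of $f^n(P)\cup\{0\}$ pulls back along $(v,n-1)$.
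\end{itemize}
\end{definition}

\begin{prop}\label{prop:tight}
For almost every $t_0$ and every $\eta$, the map $f_{t_0}$ has no $\eta$-tight return at sufficiently small scales.
\end{prop}

\begin{proof}
Let $\mathcal W_k$ be the open set of parameters with an attracting periodic point in $U(1/k)$. By Lemma \ref{lem:basic}, $\bigcap_k\mathcal W_k$ is empty. So almost every $t_0$ is non-degenerate and is a density point of the complement of some $\mathcal W_k$.

Suppose that such a map has $\eta$-tight returns $(P,n)$ at arbitrarily small scales $\rho$, say with $P$ on the right of $0$. Then $n\to\infty$ as $\rho\to0$, because $0<|\xi_n^+|\le\rho$. The constants below depend on $\eta$ but not on $\rho$.

Apply Lemma \ref{lem:param} with $N=n-1$, taking for $T$ the closed $\eta\rho/2$-neighborhood of the convex hull. Since $W_0\supset f(P)$, we have $D_0\le C\rho^{1-\ell}$. Fix a small $\gamma<\eta/4$, and consider $t\in\omega$ with $\xi(t)\in(0,\gamma\rho)$. Item ii), with $\delta=\eta\rho/4$, applies on a ball of radius $c\rho^\ell$ around $v(t)$. If $\gamma$ is small, this ball contains $f_t((0,2\gamma\rho])$, and
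$$(f_t^n)'\le C\rho^{1-\ell}(\gamma\rho)^{\ell-1}=C\gamma^{\ell-1}\le\tfrac14\quad\text{on }(0,2\gamma\rho].$$
So $f_t^n$ maps $(0,2\gamma\rho]$ into $[\xi(t),\frac32\gamma\rho]$ and has an attracting fixed point there.

By item i), a proportion at least $c\gamma$ of $\omega$ lies in $\mathcal W_k$. As $t_0\in\omega$ and $|\omega|\to0$, this contradicts the choice of $t_0$.
\end{proof}

\section{Backward contraction}\label{sec:BC}

Proposition \ref{prop:main} follows from Proposition \ref{prop:tight} and the next statement, which concerns a single map.

\begin{prop}\label{prop:BC}
Let $f$ be non-degenerate. Suppose that, for every $\eta$, it has no $\eta$-tight return at sufficiently small scales. Then $f$ is backward contracting.
\end{prop}

We first dispose of a trivial case on the circle. If every iterate is smooth on $(0,1)$, then all images lie in the compact interval $[v^+,v^-]\subset(0,1)$, and there is nothing to prove. We assume that this is not the case. The iterates considered below have $\xi_n^\pm$ close to $0$, hence $n$ large, so they are not smooth on the whole of $(0,1)$.

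\subsection{Cuts}

The following notion is a quantitative version of Hofbauer's cutting times \cite{Ho}.

\begin{definition}[Cut]
A right cut consists of a time $n\ge1$ and a length $y>0$ such that $f^n$ is smooth on $(0,y]$ and maps $(0,y)$ onto a side $(-a,0)$. We attach to it the following data.
\begin{itemize}
\item[i)] $(0,\hat y)$ is the largest right side on which $f^n$ is smooth. Its image is $(-a,b)$, with $b>0$.
\item[ii)] $(p,v^+]$ is the largest interval of this form on which $f^{n-1}$ is smooth. Its image is $(-a-\Delta,-a]$, with $\Delta>0$.
\end{itemize}
Left cuts, and their positive numbers $y,\hat y,a,b,\Delta$, are defined symmetrically.
\end{definition}

Thus $\Delta$ and $b$ measure the Koebe space at the two ends of $[-a,0]$. Directly from the definition, two cuts of the same sign satisfy
\begin{equation}\label{eq:order}
n'\le n\quad\Longrightarrow\quad y'\ge y.
\end{equation}
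By \eqref{eq:power}, we can fix $\kappa\in(0,1)$ such that, for all small $a$,
\begin{equation}\label{eq:kappa}
u^\pm(\kappa a)\le\tfrac1{10}u^\pm(a/2).
\end{equation}
A cut is \emph{wide} if $y\ge\kappa a$. It is \emph{admissible} if it is wide and $b\ge a$. We will show that admissible cuts cannot have arbitrarily small $a$. The first lemma deals with the case where $b$ is too small.

\begin{lem}\label{lem:upper}
For every wide cut with $a$ small enough, there is an admissible cut, of either sign, with $n'\le n$ and $a'\le a$.
\end{lem}

\begin{proof}
We use induction on $n$. Consider a wide right cut with $b<a$. The point $\hat y$ is not in $\partial I$, since $b$ is small. So $f^k(\hat y)=0$ for some $1\le k<n$. Then $(k,\hat y)$ is a right cut; let $(-a_1,0)$ be its image. If $a_1\le a$, this cut is wide, and the induction hypothesis applies.

Suppose that $a_1>a$. The map $F=f^{n-k}$ is smooth on $(-a_1,0)$ and sends it onto $(-a,b)$. It defines a left cut with $a'=b$ and $b'\ge a>a'$. It remains to show that this cut is wide.

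We have $F(-a)>-a$. If $F$ had a fixed point in $(-a,0)$, the leftmost one would have multiplier at most $1$. This is impossible for small $a$, by non-degeneracy and Lemma \ref{lem:basic}. Hence $F(-b/2)>-b/2$.

Let $g$ be the inverse branch of $f^{n-k-1}$ with $g\circ F=f$, restricted to $(-b,b)$. Then
$$g(b)-g(0)=u^-(y'),\qquad g(b)-g(-b/2)\ge u^-(b/2).$$
Lemma \ref{lem:koebe} i), applied to the points $-b/2,0,b$, gives $g(b)-g(0)\ge\frac18\big(g(0)-g(-b/2)\big)$. So $u^-(y')\ge\frac19u^-(b/2)$, and \eqref{eq:kappa} gives $y'\ge\kappa a'$.
\end{proof}

\subsection{Lack of space forces a longer side}

An admissible cut can fail to be a tight return only because $\Delta$ is tiny. We show that this has a strong consequence for earlier times.

\begin{lem}\label{lem:lower}
For every admissible cut with $a$ small enough, there is a cut of the same sign with $n'<n$, $a'\le3a$ and $y'\ge10y$. In particular this cut is wide.
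\end{lem}

\begin{proof}
Consider a right cut, and write $v=v^+$. By \eqref{eq:power}, fix an integer $L$ such that $u(y')\ge(26/25)^Lu(y)$ implies $y'\ge10y$. Then fix $\eta<\kappa$, much smaller than $L^{-2}$. Finally take $a$ small in terms of $\eta$.\\

\textbf{Step 1: a chain of cuts.} We build right cuts indexed by $k=0,1,\dots$, starting with the given one. They will satisfy $b_k\ge a$ and $y_k\ge\kappa a$.

Suppose that $a_k<2a$. Then $\Delta_k\le\eta a$, since otherwise the $k$-th cut would be an $\eta/3$-tight return at scale $3a$. In particular $p_k$ is finite and is not in $\partial I$. So $f^{m_k-1}(p_k)=0$ for some $1\le m_k<n_k$, and $f^{m_k-1}$ maps $(p_k,v)$ onto a side $(0,e_k)$. Set $n_{k+1}=n_k-m_k$. The map $f^{n_{k+1}}$ is smooth on $(0,e_k]$ and on the adjacent interval $f^{m_k}((0,\hat y_k))$. It sends these onto $(-a_k-\Delta_k,-a_k]$ and $(-a_k,b_k)$. It therefore defines a cut, with
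$$a_{k+1}=a_k+\Delta_k,\qquad b_{k+1}\ge b_k,\qquad f^{n_{k+1}}(e_k)=-a_k.$$
By \eqref{eq:order}, $y_{k+1}\ge y_k$. Since the times decrease, we also have $p_{k+1}\le p_k$.

For $0\le r\le2L$, let $k_r$ be the first index with $a_{k}\ge(1+\frac r{2L})a$. We stop at $k_{2L}$, where $a_k\le3a$. Call the sets of integers $[k_r,k_{r+1})$ \emph{blocks}. The sum of $\Delta_k$ over a block is at least $a/(4L)$.\\

\textbf{Step 2: $p_k$ is not constant on any block.} Suppose that $p_k=p$ on a block $[i,j)$. Then $m_k=m$ is constant there too. Let $h=f^m$. For $i\le k<j$, the map $f^{n_k-1}$ sends $(p,v]$ onto $J_k=(-a_{k+1},-a_k]$. So for $i\le k<j-1$, the map $h$ is smooth on $J_{k+1}$ and sends it onto $J_k$. Hence $h$ is smooth on $J=(-a_j,-a_{i+1}]$, and
$$0\le h(x)-x\le2\eta a\ \text{ on }J,\qquad|J|\ge a/(8L).$$
The map $h$ is also smooth on the adjacent interval $f^{n_{i+1}}((0,\hat y_i))=(-a_{i+1},z)$, which forces $z\le0$. It sends this interval onto $(-a_i,b_i)$. Thus
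\begin{equation}\label{eq:jump}
h(z^-)-z\ge b_i\ge a.
\end{equation}
By the mean value theorem, there are points $x_1$ and $x_2$, in the first and last thirds of $J$, where $h'=1+O(\eta L)$. We have $x_2-x_1\ge a/(24L)$ and $z-x_2\le3a$. Since $(h')^{-1/2}$ is convex, $h'\le1+O(\eta L^2)$ on $[x_2,z)$. So $h(z^-)-z\le O(\eta L^2)\,a$, which contradicts \eqref{eq:jump}.\\

\textbf{Step 3: if $k<l<k_{2L}$ and $p_k\ne p_l$, then $y_k<e_l$.} In this case $p_k\in(p_l,v)$. Since $f^{n_l-1}$ is smooth there, $m_k\ge n_l>m_l$. The point $f^{m_l-1}(p_k)$ lies in $(0,e_l)$, and it reaches $0$ after $m_k-m_l<n_k$ iterations. As $f^{n_k}$ is smooth on $(0,y_k]$, this point is larger than $y_k$.\\

\textbf{Step 4: every block contains an index $l$ with $u(y_{l+1})\ge\frac{26}{25}u(e_l)$.} The block contains an index $l$ with $\Delta_{l+1}\ge\Delta_l/2$. Indeed, otherwise the sum of $\Delta_k$ over the block would be at most $2\eta a$. For this index, the inverse branch $g$ of $f^{n_{l+1}-1}$ is defined on $(-a_{l+1}-\Delta_l/2,\,b_{l+1})$, and
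$$g(-a_{l+1})=v,\qquad g(-a_l)=f(e_l),\qquad g(0)=f(y_{l+1}).$$
Apply Lemma \ref{lem:koebe} i) to the equally spaced negative points $-a_{l+1}$, $-a_l$ and $-a_l+\Delta_l$. It gives $u(y_{l+1})-u(e_l)\ge\frac1{25}u(e_l)$.\\

\textbf{Conclusion.} Take $l$ as in Step 4 in the block $[k_{r+1},k_{r+2})$. By Step 2, $p_{k_r}>p_l$. Step 3 then gives
$$u(y_{k_{r+2}})\ge u(y_{l+1})\ge\tfrac{26}{25}u(e_l)\ge\tfrac{26}{25}u(y_{k_r}).$$
So $u(y_{k_{2L}})\ge(26/25)^Lu(y)$, and the cut of index $k_{2L}$ has the required properties.
\end{proof}

\begin{lem}\label{lem:nocut}
The number $a$ is bounded away from $0$ over all admissible cuts.
\end{lem}

\begin{proof}
Choose $a_*>0$ such that, whenever an admissible cut has $a\le a_*$, we can apply Lemma \ref{lem:lower} and then Lemma \ref{lem:upper}. This produces a new admissible cut. Its time is strictly smaller, and $a$ has been multiplied by at most $3$.

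Start from an admissible cut with $a\le a_*$, and repeat this operation. The times decrease, so after some number $R$ of operations we reach a cut with $a>a_*$. The $R$ cuts to which the operation was applied all have $a\ge3^{-R}a_*$, hence $y\ge\kappa3^{-R}a_*$. At least $R/2$ of them have the same sign. By Lemma \ref{lem:lower} and \eqref{eq:order}, $y$ is multiplied by at least $10$ from each of these to the next. Therefore
$$10^{R/2-1}\,\kappa\,3^{-R}a_*\le|I|.$$
Since $\sqrt{10}>3$, this bounds $R$, and so it bounds the initial value of $a$ from below.
\end{proof}

\subsection{Proof of Proposition \ref{prop:BC}}

Suppose that \eqref{eq:BC} fails for some $\eps\le1$ and arbitrarily small $\rho$. Let $P$ be a side with $|P|\ge\eps\rho$, and let $n\ge1$ be the least integer such that $f^n$ is smooth on $P$ and $f^n(P)\subset U(\rho)$. Pick $x\in P$.

If $U(2\rho)$ pulls back along $(fx,n-1)$, the pullback contains the closure of $f(P)$. Then $(P,n)$ is an $\eps$-tight return at scale $\rho$, which is excluded.

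Otherwise, Lemma \ref{lem:obstr} gives $1\le k<n$ and a side containing $f^kx$, say a right side. With $j=n-k$, the interval $U(2\rho)$ pulls back along $(v^+,j-1)$, by an inverse branch $g$. Let $P'$ be the smallest right side containing $f^k(P)$. By minimality of $n$, $|P'|\ge\rho$. Also $f(P')$ lies in $g(U(2\rho))$, and
$$f^j(P')\subset(\xi_j^+,\rho),\qquad\xi_j^+>-2\rho.$$
If $\xi_j^+\ge-\frac32\rho$, then $(P',j)$ is a $\frac13$-tight return at scale $\frac32\rho$, which is again excluded.

So $\xi_j^+<-\frac32\rho$. Then $j$ is the time of a right cut with $a=|\xi_j^+|<2\rho\le b$. The distortion of $g$ on $[-\rho,\rho]$ is at most $9$, and $v^+<g(-\rho)$. Hence
$$u(y)=g(0)-v^+\ge\tfrac1{10}\big(g(\rho)-v^+\big)\ge\tfrac1{10}u(\rho)\ge\tfrac1{10}u(a/2).$$
By \eqref{eq:kappa}, this cut is admissible. For small $\rho$, this contradicts Lemma \ref{lem:nocut}.\qed

\section{Preimages of small sets}\label{sec:meas}

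In this section $f$ is non-degenerate and backward contracting. The scheme, with nice intervals and their children, is that of \cite{RL,BRSS}. We give full proofs, because $f$ is discontinuous and our neighborhoods of $0$ are symmetric even when $\ell_-\ne\ell_+$.

\subsection{Nice intervals and their children}

The first lemma is immediate from Lemma \ref{lem:obstr} and \eqref{eq:BC}.

\begin{lem}\label{lem:entry}
Given $K\ge1$, the following holds for small $\rho$. If $x,\dots,f^{n-1}x$ are outside $U(\rho)$ and $f^nx\in U(K\rho)$, then $U(K\rho)$ pulls back along $(x,n)$.
\end{lem}

\begin{lem}\label{lem:small}
Given $\eps\in(0,1]$, the following holds for small $\rho$. Let $n\ge1$, and suppose that $x$ and $f^nx$ belong to $U(\rho)$. If $f^n$ is smooth on an interval $T\ni x$ and $f^n(T)\subset U(2\rho)$, then $|T|\le\eps\rho$.
\end{lem}

\begin{proof}
We use induction on $n$. Suppose that $f^kx\in U(\rho)$ for some $0<k<n$. The induction hypothesis gives first $f^k(T)\subset U(2\rho)$, and then $|T|\le\eps\rho$.

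Now let $n$ be the first return time, and take $K$ large in terms of $\eps$. If $U(K\rho)$ pulls back along $(x,n)$, then $T$ is $\eps^{-1}$-inside the pullback, by Lemma \ref{lem:koebe}. The pullback does not contain $0$, so $|T|\le\eps\rho$. If it does not pull back, the side $P$ of Lemma \ref{lem:obstr} is shorter than $\rho$, by \eqref{eq:BC}. This forces $k=0$ in that lemma. Then $f^n$ is smooth on $P\cup T$ and maps it into $U(K\rho)$, and \eqref{eq:BC} concludes.
\end{proof}

\begin{lem}\label{lem:nice}
For small $\rho$, there is an open interval $V_\rho$ with $U(\rho)\subset V_\rho\subset U(2\rho)$ such that $f^n(\partial V_\rho)$ is disjoint from $U(50\rho)$ for all $n\ge1$.
\end{lem}

\begin{proof}
Let $R=50\rho$. We show by induction on $n$ that every compact interval $T\subset[-2R,2R]\setminus\{0\}$ of length $\rho$ contains a point whose iterates $1,\dots,n$ avoid $U(R)$. We may assume that there is a first $k\in[1,n]$ such that $f^k(T)$ meets $U(R)$. Then $f^k$ is smooth on $T$. By Lemma \ref{lem:small} at scale $3R$, $f^k(T)$ is not contained in $U(2R)$. So it contains one of the intervals $\pm[R,R+\rho]$, and we apply the induction hypothesis to this interval with $n-k$.

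By compactness, each of the intervals $\pm[\rho,2\rho]$ contains a point that never returns to $U(R)$. These two points bound $V_\rho$.
\end{proof}

Suppose that $V_\rho$ pulls back along $(v^\pm,j-1)$, with $j\ge1$, to an interval $W$. The largest side $P$ of the corresponding sign with $f(P)\subset W$ is called a \emph{child} of $V_\rho$, of time $j$. By \eqref{eq:BC} it is short, so $f(P)$ is a component of $W\setminus\{v^\pm\}$.

\begin{lem}\label{lem:children}
Given $\eps>0$, for small $\rho$ the children of $V_\rho$ satisfy $\sum_P\sqrt{|P|}\le\eps\sqrt\rho$.
\end{lem}

\begin{proof}
Let $P$ and $P'$ be children of the same sign, with times $j<j'$ and pullbacks $W$ and $W'$. The interval $J=f^{j-1}(W')$ contains $\xi_j\in V_\rho$ and is mapped onto $V_\rho$ by $f^{j'-j}$. So it avoids $\partial V_\rho$, and $J\subset V_\rho$. We claim that $J$ is $5$-inside $V_\rho$.

By Lemma \ref{lem:small}, $|J|\le\rho/20$. This proves the claim if $\xi_j\in U(\rho/2)$. Otherwise let $k\le j'-j$ be the first return time of $\xi_j$ to $V_\rho$. As above, $f^k(J)\subset V_\rho\subset U(2\rho)$. By Lemma \ref{lem:entry}, $U(50\rho)$ pulls back along $(\xi_j,k)$. The pullback avoids $\partial V_\rho$, so it lies in $V_\rho$. Lemma \ref{lem:koebe} with $\tau=12$ gives the claim.

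By Lemma \ref{lem:koebe} again, $W'$ is $2$-inside $W$, so $|f(P')|\le\frac12|f(P)|$. By \eqref{eq:power}, the sum over the children of one sign is at most a constant times its first term. That term is $o(\sqrt\rho)$ by \eqref{eq:BC}.
\end{proof}

\subsection{The main estimate}

Let $\phi(\theta)=(1+|\log\theta|)^{-2}$ for $0<\theta\le1$, and $\phi(0)=0$. This function is increasing, and $\theta\le C\phi(\theta)$. Also, if $\theta'\le\min(1,C\theta^{1/\ell_\pm})$, then $\phi(\theta')\le C'\phi(\theta)$.

\begin{prop}\label{prop:preim}
There are $a_0>0$ and $M$ such that, for all $a\le a_0$, all Borel sets $A\subset U(a)$ and all $n\ge0$,
$$|f^{-n}A|\le M\sqrt a\ \phi\big(|A|/2a\big).$$
\end{prop}

\begin{proof}
Let $q\ge6$ be a number to be chosen. The constants $C$ below do not depend on $q$. Let $\theta=|A|/2a$ and $V=V_{qa}$. We split $f^{-n}A$ in two parts.

The first part consists of the points $x$ such that $V$ pulls back along $(x,n)$. Distinct pullbacks are disjoint and lie in $f^{-n}U(2qa)$. By Lemma \ref{lem:koebe}, applied on $U(qa/2)$, the set $f^{-n}A$ fills a proportion at most $C\theta/q$ of each.

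For any other $x\in f^{-n}A$, Lemma \ref{lem:obstr} gives a child $P$, of time $j=j(P)\le n$, such that $f^{n-j}x$ belongs to $A_P=P\cap f^{-j}A$. Say $P$ is a right side, and let $g$ be the corresponding inverse branch of $f^{j-1}$ on $V$. Since $A_P$ is not empty, $f(P)$ contains $g((a,3a))$. So
$$|f(A_P)|\le|g(A)|\le C\theta|f(P)|.$$
By \eqref{eq:power}, $|A_P|\le C\theta^{1/\ell}|P|$. Altogether,
\begin{equation}\label{eq:rec}
|f^{-n}A|\le\frac{C\theta}q\,|f^{-n}U(2qa)|+\sum_{j(P)\le n}|f^{-(n-j(P))}A_P|,\qquad\phi\Big(\frac{|A_P|}{2|P|}\Big)\le C\phi(\theta).
\end{equation}

Let $\eps$ satisfy $\eps^2q\le1$. Take $a_0$ so small that Lemma \ref{lem:children} holds for $\rho\le qa_0$; in particular $|P|\le a$. Let $M=|I|/\sqrt{a_0}$. We argue by induction on $n$ and, for fixed $n$, on the least integer $r$ with $(2q)^ra>a_0$. We have $|f^{-n}U(2qa)|\le M\sqrt{2qa}$. This follows from the choice of $M$ if $2qa>a_0$, and from the induction on $r$ otherwise. The induction on $n$ applies to each set $A_P\subset U(|P|)$. So \eqref{eq:rec} gives
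$$|f^{-n}A|\le M\sqrt a\,\phi(\theta)\Big(\frac C{\sqrt q}+C\eps\sqrt q\Big).$$
The last factor is at most $1$ if we choose first $q$ large and then $\eps$ small.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Lemma \ref{lem:basic} and Proposition \ref{prop:main}, we may assume that $f=f_{t_0}$ is non-degenerate and backward contracting.

\subsection{Covering by the basins}

Let $Y$ be the set of points whose orbit is defined for all times and accumulates on $0$. By Lemma \ref{lem:basic} iii), almost every point lies in $Y$ or in the basin of an attracting cycle. The next lemma uses a density argument of Blokh and Lyubich \cite{BL}.

\begin{lem}\label{lem:density}
If a Borel set $E\subset Y$ has positive measure and $f(E)\subset E$, then $|E\cap U(a)|/2a\to1$ as $a\to0$.
\end{lem}

\begin{proof}
Let $x\in E$ be a density point, and let $n$ be its first entry time into $U(a)$. By Lemma \ref{lem:entry}, $U(Ka)$ pulls back along $(x,n)$, where $K\to\infty$ as $a\to0$. By Lemma \ref{lem:koebe}, the pullback of $U(a)$ has length $O(1/K)$, and $f^n$ has bounded distortion on it. So the proportion of $E$ tends to $1$ in this pullback, and hence in $U(a)$.
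\end{proof}

Suppose that $f$ has an attracting cycle. Its basin contains a side, so Lemma \ref{lem:density} gives $|Y|=0$. Thus almost every point converges to one of at most two attracting cycles, and has a negative exponent.

Suppose that $f$ has no attracting cycle. Then $Y$ has full measure, and any two forward invariant sets of positive measure intersect. So every completely invariant set has zero or full Lebesgue measure. An absolutely continuous invariant probability $\mu$ is then necessarily ergodic. Moreover, the Birkhoff averages of any $\mu$-integrable function converge to its integral Lebesgue-almost everywhere. In particular the basin of $\mu$ has full measure.

It remains to construct a hyperbolic $\mu$ in the second case, and to locate the critical values in the first.

\subsection{Absolute continuity}

Assume that $f$ has no attracting cycle. Fix $V=V_\rho\subset U(a_0)$. Let $E_k$ be the compact set of points $x$ such that $x,\dots,f^{k-1}x$ avoid $V$. Then $\bigcap_kE_k=X_V$ is expanding. By compactness, $(f^k)'$ is exponentially large on $E_k$, so the components of $E_k$ are exponentially short. Their endpoints are in $\partial I$ or are mapped to $\partial V$, so they belong to $X_V$. Lemma \ref{lem:basic} iii) then gives $|E_k|\le Ce^{-ck}$.

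Let $B$ be a Borel set, and let $B_k=V\cap f^{-1}E_k\cap f^{-k}B$. Splitting according to the last visit to $V$, we get
$$|f^{-n}B|\le|E_n\cap f^{-n}B|+\sum_{k=0}^n|f^{-(n-k)}B_k|\le|E_n\cap f^{-n}B|+M\sqrt{a_0}\sum_{k\ge0}\phi\Big(\frac{|B_k|}{2a_0}\Big).$$
By \eqref{eq:power}, $|B_k|$ is exponentially small in $k$, uniformly in $B$. So the $k$-th term of the series is $O((1+k)^{-2})$. For fixed $k$, it tends to $0$ with $|B|$. Likewise $\sup_n|E_n\cap f^{-n}B|$ tends to $0$ with $|B|$. Therefore
$$\sup_n|f^{-n}B|\to0\quad\text{as }|B|\to0.$$

Let $\mu$ be a weak limit of the averages of the forward images of normalized Lebesgue measure. By this estimate, $\mu$ is absolutely continuous. It is invariant because it gives no mass to the discontinuity. By Proposition \ref{prop:preim},
\begin{equation}\label{eq:mu}
\mu(U(a))\le C\sqrt a.
\end{equation}
In particular $\log f'$ is $\mu$-integrable.

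\subsection{Positivity of the exponent}

Fix $\eps>0$, and let $a$ be small. Let $x\in U(a)$ have first return time $n=n(x)$, and say $x>0$. By Lemma \ref{lem:entry}, $U(4a)$ pulls back along $(fx,n-1)$, by an inverse branch $g$. Let $T=[x,x')$ be the largest interval with $f(T)\subset g(U(2a))$. By Lemma \ref{lem:small}, $|T|\le\eps a$. Hence $f^n(T)$ reaches the endpoint $2a$, so that $|f^n(T)|\ge a$, while $|f(T)|\le C\eps a^{\ell_+}$. Bounded distortion gives $(f^{n-1})'(fx)\ge c\,a^{1-\ell_+}/\eps$. With $\ell=\max(\ell_-,\ell_+)$, we obtain
\begin{equation}\label{eq:ret}
(f^{n(x)})'(x)\ge\frac c\eps\Big(\frac{|x|}a\Big)^{\ell-1}.
\end{equation}

The function $s\mapsto s^{-1/4}\mu(U(s))$ is continuous. It is positive because $\mu(Y)=1$, and it tends to $0$ at $0$ by \eqref{eq:mu}. So there are arbitrarily small $a$ at which it attains its maximum over $(0,a]$. For such an $a$,
$$\int_{U(a)}\log\frac a{|x|}\,d\mu=\int_0^\infty\mu\big(U(ae^{-s})\big)\,ds\le4\mu(U(a)).$$
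Kac's formula and \eqref{eq:ret} now give
$$\int\log f'\,d\mu=\int_{U(a)}\log(f^{n(x)})'(x)\,d\mu\ge\mu(U(a))\Big(\log\frac c\eps-4(\ell-1)\Big).$$
This is positive if $\eps$ is small. So $\mu$ is hyperbolic, and $f$ is stochastic.

\subsection{Critical values in the regular case}

Let $\mathcal N^\pm$ be the closed set of parameters for which $v^\pm$ is not in the basin of an attracting cycle. After discarding a null set, we may assume that $t_0$ is a density point of each of these two sets to which it belongs.

Suppose that $f$ has an attracting cycle and that $t_0\in\mathcal N^-$; the case of $\mathcal N^+$ is symmetric. We will apply Lemma \ref{lem:param} i) to $v^-$, with $\tau$ fixed and $N$ arbitrarily large. It suffices to find an interval $J\subset T$, with $|J|/|T|$ bounded below, that lies in the basin of an attracting cycle of $f_t$ for all $t$ in a fixed neighborhood of $t_0$. This contradicts the density property of $t_0$.

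Suppose first that the orbit of $v^-$ accumulates on $0$. By Lemma \ref{lem:basic} ii), $v^+$ is attracted to a cycle. So a fixed right side lies in a basin for all $t$ near $t_0$. Let $N$ be the first entry time of $v^-$ into $U(a)$, with $a$ small. By Lemma \ref{lem:entry}, we can take $T'=U(2a)$, $T=[-a,a]$ and $J=(0,a)$.

Otherwise $v^-$ lies in an expanding set $X_V$. Its orbit has a limit point $z$ in the interior of $I$, since it avoids the repelling endpoints. By expansion, a fixed neighborhood $T'$ of $z$ pulls back along $(v^-,N)$ for infinitely many $N$, with $f^N(v^-)\to z$. Let $T\subset T'$ be a smaller compact neighborhood of $z$. The basins are open and have full measure, so $T$ contains a non-trivial compact interval $J$ lying in one of them. It stays in a basin for $t$ near $t_0$.

So both critical values are attracted, and $f$ is regular. This proves Theorem \ref{thm:main}.\qed

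\begin{proof}[Proof of Corollary \ref{cor:main}]
In i), the branches have Schwarzian derivative $(1-\ell_\pm^2)/(2x^2)<0$, and the endpoints have multipliers $\ell_\pm(1+|v^\pm|)>1$. Along a line $t\mapsto(v^-+t,v^++t)$, we have $\partial_tf_t(x)=1-|x|^{\ell_\pm}$, so the family is monotone. The proof of the theorem shows that almost every map on the line is non-degenerate, is backward contracting, and has either no attracting cycle or both critical values attracted. These conditions are Borel and imply the conclusion, so Fubini's theorem applies.

In ii), $f_t'=2d\sin^2\pi x$. The function $1/\sin\pi x$ has positive second derivative on $(0,1)$, so the Schwarzian derivative is negative. The family is monotone, with $\ell_\pm=3$.
\end{proof}

\begin{rmq}
The proof also shows that two kinds of maps form null sets in every monotone family. The first are the maps with arbitrarily small renormalization intervals, that is, intervals around $0$ whose two sides are mapped smoothly back into the interval. The longer side would violate \eqref{eq:BC}. The second are the maps with a wandering interval. The orbits of its two halves would give disjoint forward invariant subsets of $Y$ of positive measure, against Lemma \ref{lem:density}.
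\end{rmq}

\section*{Index of notations}
\addcontentsline{toc}{section}{Index of notations}
\begin{tabular}{ll}
$v^\pm$, $\ell_\pm$, $\xi_n^\pm$ & critical values, critical orders, and the points $f^{n-1}(v^\pm)$\\
$U(\rho)$ & the interval $(-\rho,\rho)$\\
$u^\pm(y)$ & length of the image of a side of length $y$\\
$n,y,\hat y,a,b,p,\Delta$ & data of a cut (Section \ref{sec:BC})\\
$V_\rho$ & the interval of Lemma \ref{lem:nice}\\
$X_V$ & points that avoid $V$ and the basins of attracting cycles\\
$Y$ & points whose orbit accumulates on $0$
\end{tabular}

\end{document}
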